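# Vector bundles from modules of constant Jordan type: realization, Frobenius descent, and the conjectures of Rickard and Suslin

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedlander and Pevtsova attached vector bundles on $\mathbb P(G)$ to modules of constant Jordan type for an infinitesimal group scheme $G$. We prove that, for every $G$, every vector bundle on the variety $\mathbb P(G)$ arises in this way after pullback by a fixed power of Frobenius. For elementary abelian groups and odd $p$, we determine exactly which bundles come from modules of stable type $[1]^s$. We also prove the conjectures of Rickard and Suslin on the ranks of these bundles.

## 1. Introduction

Throughout, $k$ is an algebraically closed field. It has characteristic $p>0$ unless stated otherwise. We write $F$ for the absolute Frobenius morphism.

### The setting

Let $G$ be an infinitesimal group scheme of height at most $h$, and let $V(G)$ be its scheme of one-parameter subgroups. Put
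$$X=(\operatorname{Proj}k[V(G)])_{\rm red},\qquad L=\mathcal O_X(p^{h-1}).$$
We assume $X\neq\emptyset$. Then $X$ is connected and $L$ is invertible.

Friedlander and Pevtsova [FP] construct an element $\Theta\in kG\otimes\Gamma(X,L)$ with $\Theta^p=0$. At a closed point $x$ it specializes to an element $\theta_x\in kG$, defined up to a nonzero scalar, and $kG$ is free over $k[\theta_x]\cong k[t]/t^p$.

A finite-dimensional $kG$-module $M$ has *constant Jordan type* $[p]^{a_p}\cdots[1]^{a_1}$ if every $\theta_x$ acts on it with exactly $a_i$ Jordan blocks of length $i$. The *stable type* omits $[p]^{a_p}$. Using the maps $\Theta:M\otimes L^n\to M\otimes L^{n+1}$, one defines subquotients of $M\otimes\mathcal O_X$ [FP, BP]:
$$\mathcal H(M)=\frac{\ker\Theta}{\operatorname{im}\Theta^{p-1}},\qquad 
\mathcal F_i(M)=\frac{\ker\Theta\cap\operatorname{im}\Theta^{i-1}}{\ker\Theta\cap\operatorname{im}\Theta^{i}}.$$

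For $G=\mathbb G_{a(1)}^r$, the algebra $kG=k[x_1,\dots,x_r]/(x_i^p)$ is the group algebra $kE$ of $E=(\mathbb Z/p)^r$. In this case $X=\mathbb P^{r-1}$ and $\Theta=\sum Y_ix_i$, where the $Y_i$ are homogeneous coordinates.

### What was known

The main theorem of [FP] says that, for $M$ of constant Jordan type, the kernels, images and cokernels of the powers of $\Theta$ are vector bundles. (Stark [St] corrects the converse stated there.) So are $\mathcal H(M)$ and $\mathcal F_i(M)$, the latter of rank $a_i$. This raises two questions: which bundles occur, and which ranks occur? The strongest earlier answers I know are the following.

* **Bundles.** For elementary abelian groups, Benson and Pevtsova [BP, Theorem 1.1] show that for any bundle $\mathcal E$ of rank $s$ on $\mathbb P^{r-1}$ there is a module $M$ of stable constant type $[1]^s$ with $\mathcal F_1(M)\cong F^*\mathcal E$ if $p$ is odd, and with $\mathcal F_1(M)\cong\mathcal E$ if $p=2$. In the other direction, they show that stable type $[1]^s$ forces $p\mid c_m(\mathcal F_1(M))$ for $1\le m\le p-2$ [BP, Theorem 1.2]. For line bundles on general support varieties, Balmer [Ba] constructs corresponding endotrivial modules after inverting $p$ in the Picard group.

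* **Ranks.** Let $E$ have rank $r\ge2$. *Rickard's conjecture* asserts that $a_j=0$ implies $p\mid\sum_{i>j}a_i$. *Suslin's conjecture* asserts that if $2\le j\le p-1$ and $a_j\ne0$, then $a_{j-1}\neq0$ or $a_{j+1}\ne0$. See [CFP, §9], [Be2] and [Be3]. Benson proved Rickard's conjecture for $j=1$ [Be2], and excluded the stable types $[j]$ for $2\le j\le p-2$ [Be1]. Further special cases are collected in [Be3].

### New results

**Theorem A.** *For every infinitesimal group scheme $G$ there is an integer $e=e(G)$ with the following property. For every vector bundle $\mathcal E$ of rank $s$ on $X$, there is a finite-dimensional $kG$-module $M$ of stable constant Jordan type $[1]^s$ with*
$$\mathcal H(M)=\mathcal F_1(M)\cong (F^e)^*\mathcal E .$$
*The assignment $\mathcal E\mapsto M$ can be chosen to be a functor to the stable module category that takes short exact sequences to triangles.*

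Here $X$ may be singular or reducible. The next theorem is the full converse of the Benson–Pevtsova theorem. It also shows that the twist in Theorem A cannot be omitted.

**Theorem B.** *Let $p$ be odd and $E=(\mathbb Z/p)^r$ with $r\ge2$. For a vector bundle $\mathcal F$ of rank $s$ on $\mathbb P^{r-1}$, the following are equivalent.*

1. *$\mathcal F\cong\mathcal F_1(M)$ for a $kE$-module $M$ of stable constant Jordan type $[1]^s$.*
2. *$\mathcal F\cong\mathcal F_1(M)$ for a $kE$-module $M$ of constant Jordan type with $a_2=0$.*
3. *$\mathcal F\cong F^*\mathcal E$ for a vector bundle $\mathcal E$.*

*In particular, these conditions imply $p^m\mid c_m(\mathcal F)$ for all $m$.*

**Theorem C.** *Let $k$ have any characteristic, and let $r\geq 2$. Let $x_1,\dots,x_r$ be commuting nilpotent operators on a finite-dimensional vector space $M$. Suppose that all combinations $\sum\lambda_ix_i$ with $\lambda\ne0$ have the same Jordan type, with $a_i$ blocks of length $i$.*

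1. *If $j\geq1$ and $a_j=0$, then $\sum_{i>j}a_i=0$ in $k$.*
2. *If $j\ge2$, $j\neq0$ in $k$, and $a_{j-1}=a_{j+1}=0$, then $a_j=0$.*

*In particular, the conjectures of Rickard and Suslin are true.*

By restriction, Theorem C applies to every infinitesimal $G$ containing $\mathbb G_{a(1)}^2$ or $\mathbb G_{a(2)}$. For both subgroups, the local operators are the nonzero linear combinations of two commuting generators [FP, §2]. Some hypothesis on $G$ is needed, since the simple restricted $\mathfrak{sl}_2$-modules have types $[1],\dots,[p]$.

**Corollary D.** *Suppose $a_1+\dots+a_{p-1}<p$. Then $[p-1]^{a_{p-1}}\cdots[1]^{a_1}$ is the stable constant Jordan type of a module for $(\mathbb Z/p)^2$ if and only if $\{1\le j\le p-1: a_j=0\}$ is an interval, possibly empty.*

We do not compute the least $e(G)$, and we do not classify the types with $p$ or more non-projective blocks.

Sections 2–4 prove Theorems C and B and Corollary D. Sections 5 and 6 prove Theorem A.

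## 2. Preliminaries

In Sections 2 and 3 the characteristic is arbitrary, except in the proof of Corollary D.

**Lemma 2.1.** *Let $t$ be a nilpotent endomorphism of a vector bundle $\mathcal V$ on a reduced $k$-scheme of finite type. Suppose that at every closed point $t$ has $a_i$ blocks of length $i$. Then locally $\mathcal V\cong\bigoplus_i(\mathcal O[t]/t^i)^{a_i}$ as an $\mathcal O[t]$-module.*

*Proof.* Each $t^i$ has constant rank and the base is reduced. Hence $\ker t^i$ is a subbundle whose formation commutes with taking fibres. At a closed point, choose a generator of each Jordan block. Lift the generator of a block of length $i$ to a local section of $\ker t^i$. The resulting map $\bigoplus(\mathcal O[t]/t^i)^{a_i}\to\mathcal V$ is an isomorphism on the chosen fibre, hence in a neighbourhood. ∎

In particular, for $M$ of constant Jordan type, the sheaves $\mathcal H(M)$ and $\mathcal F_i(M)$ are locally free, and their formation commutes with taking fibres. If the stable type is $[1]^s$, then $\mathcal H(M)=\mathcal F_1(M)$.

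In Sections 3 and 4 we work on $\mathbb P^{r-1}=\operatorname{Proj}S$, where $S=k[Y_1,\dots,Y_r]$ and $r\ge 2$, with $\Theta=\sum Y_mx_m$. For a vector bundle $\mathcal F$, the graded $S$-module $\Gamma_*(\mathcal F)=\bigoplus_{n\in\mathbb Z}\Gamma(\mathcal F(n))$ is finitely generated.

The derivatives $\partial_m=\partial/\partial Y_m$ define $k$-linear maps of sheaves $M\otimes\mathcal O(n)\to M\otimes\mathcal O(n-1)$. Since the $x_m$ commute,
$$\partial_m(\Theta^jv)=j\,x_m\Theta^{j-1}v+\Theta^j\partial_mv. \tag{1}$$

**Lemma 2.2.** *Let $\Gamma\neq0$ be a finitely generated graded $S$-module. If endomorphisms $\varphi_1,\dots,\varphi_r$ of degree $-1$ satisfy $\sum Y_m\varphi_m=c\cdot\mathrm{id}$ with $c\in k$, then $c=0$.*

*Proof.* Apply both sides to a nonzero element of least degree. ∎

## 3. The conjectures of Rickard and Suslin

Let $M$ be as in Theorem C. Take a sufficiently small affine open set $\operatorname{Spec}A\subset\{Y_\alpha\ne0\}$ and put $t=\Theta/Y_\alpha$. By Lemma 2.1,
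$$N:=M\otimes A\cong\bigoplus_iN_i,\qquad N_i=(A[t]/t^i)^{a_i}. \tag{2}$$
Each $x_m$ lies in $\operatorname{End}_{A[t]}(N)$, and
$$\sum_m (Y_m/Y_\alpha)\,x_m=t. \tag{3}$$

An endomorphism $u\in\operatorname{End}_{A[t]}(N)$ has components $u_{il}:N_l\to N_i$. We represent $u_{il}$ by a matrix over $A[t]$, well defined modulo $t^i$. If $i>l$, this matrix is divisible by $t^{i-l}$, because $t^lN_l=0$. Thus, for any endomorphisms $u$ and $v$,
$$u_{il}v_{li}\equiv0\pmod{t^{|i-l|}}. \tag{4}$$
The idea of the proof is that a missing block length makes the coefficient of $t$ in certain diagonal components independent of the decomposition (2).

**Proof of Theorem C(1).** Assume $a_j=0$. Define an $A$-linear form on $\operatorname{End}_{A[t]}(N)$ by
$$\tau(u)=\text{the coefficient of }t\text{ in }\sum_{i>j}\operatorname{tr}u_{ii}.$$
This is well defined because every $i$ in the sum is at least $2$. Since $N_j=0$,
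$$\sum_{i>j}\operatorname{tr}(uv)_{ii}\equiv\sum_{i,l>j}\operatorname{tr}(u_{il}v_{li})+\sum_{i>j>l}\operatorname{tr}(u_{il}v_{li})\pmod{t^2}.$$
The last sum is divisible by $t^2$, by (4). The first sum on the right is symmetric in $u$ and $v$. Hence $\tau(uv)=\tau(vu)$. Two choices of (2) differ by an automorphism of $N$, so $\tau$ does not depend on this choice.

Replacing $Y_\alpha$ by $Y_\beta$ multiplies $t$ by $Y_\alpha/Y_\beta$. The same generators still give a decomposition (2), and $\tau$ is multiplied by $Y_\beta/Y_\alpha$. Therefore the local sections $\tau(x_m)/Y_\alpha$ glue to a global section of $\mathcal O(-1)$. As $r\ge2$, this section is zero. Applying $\tau$ to (3) gives
$$0=\tau(t)=\sum_{i>j}a_i\quad\text{in }k. \qquad ∎$$

**Proof of Theorem C(2).** Since $j\ge2$ and $N_{j-1}=N_{j+1}=0$, it follows from (4) that
$$\rho:\operatorname{End}_{A[t]}(N)\to\operatorname{Mat}_{a_j}(A[t]/t^2),\qquad u\mapsto u_{jj}\bmod t^2,$$
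is a homomorphism of $A[t]$-algebras. Write $\rho(u)=\rho_0(u)+t\rho_1(u)$, with $\rho_0(u)$ and $\rho_1(u)$ matrices over $A$.

The generators of $N_j$, multiplied by $t^{j-1}$, give a local basis of $\mathcal F_j=\mathcal F_j(M)$. In this basis, $u$ acts on $\mathcal F_j$ by $\rho_0(u)$.

We claim that $\rho_0(x_m)=0$. A local section of $\mathcal F_j$ is represented by $\Theta^{j-1}v$ with $\Theta^jv=0$. By (1),
$$j\,x_m\Theta^{j-1}v=-\Theta^j\partial_mv\in\operatorname{im}\Theta^j.$$
Since $j\ne0$ in $k$, the claim follows.

Thus $\rho(x_m)=t\rho_1(x_m)$. For any automorphism $g$ of $N$ we obtain
$$\rho_1(g^{-1}x_mg)=\rho_0(g)^{-1}\rho_1(x_m)\rho_0(g).$$
So $\rho_1(x_m)$ defines a local endomorphism of $\mathcal F_j$ that does not depend on the choice of (2).

Replacing $Y_\alpha$ by $Y_\beta$ rescales the whole basis of $\mathcal F_j$ by one unit, and multiplies $\rho_1(x_m)$ by $Y_\beta/Y_\alpha$. Hence the local maps $\rho_1(x_m)/Y_\alpha$ glue to homomorphisms
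$$\varphi_m:\mathcal F_j\to\mathcal F_j(-1).$$
Applying $\rho_1$ to (3) gives $\sum Y_m\varphi_m=\mathrm{id}$. By Lemma 2.2, $\Gamma_*(\mathcal F_j)=0$. Therefore $\mathcal F_j=0$ and $a_j=0$. ∎

**Proof of Corollary D.** Suppose the type occurs and $a_j=a_l=0$ with $j<l\le p-1$. By Theorem C(1), $p$ divides $\sum_{j<i<l}a_i$. This sum is less than $p$, so it is zero.

For the converse we use a variant of the modules studied in [CFS]. Let $b_1,\dots,b_d$ be positive integers. For $0\le i<d$, let $M_i$ be the space of polynomials in $z$ of degree less than $b_d+\dots+b_{d-i}$. Let $x_1,x_2:M_i\to M_{i+1}$ be inclusion and multiplication by $z$, and let both vanish on $M_{d-1}$.

These operators commute. Every nonzero linear combination of them is injective on $M_i$ for $i<d-1$. Hence $\bigoplus M_i$ has constant type $[d]^{b_d}\cdots[1]^{b_1}$, and for $d\leq p$ it is a module for $(\mathbb Z/p)^2$.

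The Heller shift $\Omega$ replaces $[i]$ by $[p-i]$ in the stable type. So the modules $M\oplus\Omega M'$, with $M$ and $M'$ of the above form or zero, realize all the required types. ∎

In characteristic zero, Theorem C(1) and the same examples give a complete classification. A partition is the constant Jordan type of a pencil of commuting nilpotent matrices if and only if its set of part sizes is $\{1,\dots,d\}$ for some $d$.

## 4. Frobenius descent

We first show that a bundle on projective space with a connection is a Frobenius pullback. The proof uses the truncated Taylor series familiar from Cartier descent [Ka, §5]. Unlike Cartier's theorem, it needs no hypothesis on the curvature or the $p$-curvature.

**Proposition 4.1.** *Let $\mathcal F$ be a vector bundle on $\mathbb P^{r-1}$, $r\geq2$, and put $\Gamma=\Gamma_*(\mathcal F)$. Suppose there are $k$-linear maps $\nabla_1,\dots,\nabla_r:\Gamma\to\Gamma$ of degree $-1$ such that*
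$$\nabla_i(f\gamma)=(\partial_if)\gamma+f\nabla_i\gamma,\qquad \sum_iY_i\nabla_i\gamma=(\deg\gamma)\,\gamma \tag{5}$$
*for all $f\in S$ and all homogeneous $\gamma$. Then $\mathcal F\cong F^*\mathcal E$ for a vector bundle $\mathcal E$.*

*Proof.* Put $S'=k[Y_1^p,\dots,Y_r^p]$, graded as a subring of $S$.

*Step 1: $\Gamma$ is a graded direct summand of $S\otimes_{S'}\Gamma$, where $S$ acts on the first factor.*

The operators $\epsilon_i=Y_i\otimes1-1\otimes Y_i$ on $S\otimes_{S'}\Gamma$ commute and satisfy $\epsilon_i^p=0$. In multi-index notation, define a map of degree zero by
$$T(\gamma)=\sum_{0\le n_1,\dots,n_r<p}\frac{\epsilon^n}{n!}\,(1\otimes\nabla^n\gamma),\qquad \nabla^n=\nabla_1^{n_1}\cdots\nabla_r^{n_r}.$$
Since $[\nabla_i,Y_j]=\delta_{ij}$, we have $\nabla^nY_j=Y_j\nabla^n+n_j\nabla^{n-e_j}$, where $e_j$ is the $j$th unit vector. This does not require the $\nabla_i$ to commute with each other. Using $\epsilon_j^p=0$, we get
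$$T(Y_j\gamma)=(1\otimes Y_j)T(\gamma)+\epsilon_jT(\gamma)=(Y_j\otimes1)T(\gamma).$$
So $T$ is $S$-linear. The multiplication map $S\otimes_{S'}\Gamma\to\Gamma$ kills the image of each $\epsilon_i$, so it is a left inverse of $T$.

*Step 2: if $N$ is an indecomposable finitely generated graded $S'$-module, then $S\otimes_{S'}N$ is an indecomposable graded $S$-module.*

Let $B=\operatorname{End}_{S'}(N)$, a graded ring. Its degree-zero part $B_0$ is a finite-dimensional local algebra. Since $S$ is finite free over $S'$, the endomorphism ring of $S\otimes_{S'}N$ is $C=S\otimes_{S'}B$.

Put $\mathfrak m=(Y_1,\dots,Y_r)$. Then $C/\mathfrak mC=B/(Y_1^p,\dots,Y_r^p)B$, whose degree-zero part is a quotient of $B_0$. So every idempotent of $C_0$ is congruent to $0$ or $1$ modulo $\mathfrak mC$. The image $W$ of an idempotent in $\mathfrak mC$ satisfies $W=\mathfrak mW$, so it is zero. Hence $0$ and $1$ are the only idempotents of $C_0$.

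*Step 3: conclusion.*

Decompose $\Gamma$ into indecomposable graded $S'$-modules. By Steps 1 and 2 and the Krull–Schmidt theorem, the graded $S$-module $\Gamma$ is a direct sum of modules $S\otimes_{S'}N$ with $N$ indecomposable. Each such $N$ is concentrated in a single congruence class of degrees, say $a$ modulo $p$.

Restrict $\nabla_i$ to the summand $S\otimes_{S'}N$ and project back onto it. The resulting operators $\nabla_i'$ satisfy (5). The operators $\partial_i\otimes1$ satisfy the same Leibniz rule, and $\sum Y_i(\partial_i\otimes1)$ acts in degree $n$ as $n-a$. So the maps $\varphi_i=\nabla'_i-\partial_i\otimes1$ are $S$-linear, and $\sum Y_i\varphi_i=a\cdot\mathrm{id}$. By Lemma 2.2, $p\mid a$.

Thus $\Gamma$ is extended from an $S'$-module concentrated in degrees divisible by $p$. Since $k$ is perfect, $S'=S^p$. Hence $\mathcal F\cong F^*\mathcal E$ for a coherent sheaf $\mathcal E$. This sheaf is locally free because $F$ is faithfully flat. ∎

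**Proof of Theorem B.** The implication (3)⇒(1) is [BP, Theorem 1.1], stated in the introduction. The implication (1)⇒(2) holds because $p$ is odd.

Assume (2). By Lemma 2.1, the condition $a_2=0$ gives
$$\ker\Theta^2\subset\ker\Theta+\operatorname{im}\Theta,\qquad \ker\Theta\cap\operatorname{im}\Theta\subset\operatorname{im}\Theta^2. \tag{6}$$
Identify $\mathcal F=\mathcal F_1(M)$ with $(\ker\Theta+\operatorname{im}\Theta)/\operatorname{im}\Theta$. For a local section $v$ of $(\ker\Theta)(n)$, put
$$\nabla_i[v]=[\partial_iv].$$

By (1), $\Theta^2\partial_iv=-2x_i\Theta v=0$. So $[\partial_iv]$ lies in $\mathcal F(n-1)$, by the first inclusion in (6).

If $[v]=0$, the second inclusion gives $v=\Theta^2w$ locally. Then $\partial_iv=2x_i\Theta w+\Theta^2\partial_iw$ lies in $\operatorname{im}\Theta$.

Thus $\nabla_i:\mathcal F(n)\to\mathcal F(n-1)$ is a well-defined $k$-linear map of sheaves. The identities (5) follow from the Leibniz and Euler identities for the $\partial_i$. Proposition 4.1 now gives (3).

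The last assertion follows from $c_m(F^*\mathcal E)=p^mc_m(\mathcal E)$. ∎

## 5. A strict action of cohomology classes

We return to an arbitrary infinitesimal group scheme $G$. The ring $H^{\rm ev}(G,k)$ is finitely generated [FS]. Choose $c>0$ such that $\bigoplus_nH^{2cn}(G,k)$ is generated by classes $\zeta_0,\dots,\zeta_m\in H^{2c}(G,k)$. Let $P=k[z_0,\dots,z_m]$, and let $I$ be the radical of the kernel of
$$P\to H^{\rm ev}(G,k),\qquad z_i\mapsto\zeta_i.$$

The argument of [BP] uses finite resolutions by sums of line bundles $\mathcal O(n)$, which need not exist on $X$. Instead, we make powers of the relations in $I$ hold strictly on a complex that represents $k$.

Regard $P$ and its graded quotients as differential graded (dg) algebras, with $\deg z_i=2c$ and zero differential. Call a graded quotient $R$ of $P$ *admissible* if there is a dg $kG\otimes R$-module $Q$ with the following two properties.

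* **(a)** $Q\cong k$ in the derived category $D(kG)$, and $z_i$ acts there as $\zeta_i$.
* **(b)** Every homogeneous element of $I$ has a power that acts as zero on $Q$ in $D(kG\otimes R)$.

**Proposition 5.1.** *There is an admissible quotient $R=P/J$ with $\sqrt J=I$.*

This follows from the next two lemmas, applying the second to each member of a finite set of homogeneous generators of $I$.

**Lemma 5.2.** *$P$ is admissible.*

*Proof.* We tensor together one complex for each class, in the spirit of Benson and Carlson [BC]. Choose projective resolutions $Q_i$ of $k$, and chain maps $z_i:Q_i\to Q_i[2c]$ representing $\zeta_i$. Put $Q=Q_0\otimes_k\dots\otimes_kQ_m$, with the diagonal action of $G$. The $z_i$ act on different factors, so they commute, and (a) holds.

Let $W$ be the span of the $z_i$. The Koszul resolution of $P$ as a bimodule gives an exact sequence of dg $kG\otimes P$-modules
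$$0\to P\otimes\Lambda^{m+1}W\otimes Q\to\dots\to P\otimes W\otimes Q\to P\otimes Q\to Q\to0,$$
where $P$ acts on the first factor of each tensor product. So in $D(kG\otimes P)$ the object $Q$ is an iterated extension of $m+2$ *induced* objects, meaning objects $P\otimes V$ with $V\in D(kG)$.

A homogeneous element of $I$ has a power $g$ with $g(\zeta)=0$. By (a), $g$ acts as zero on $Q$ in $D(kG)$. By adjunction, $g$ annihilates every morphism from an induced object to a shift of $Q$. By induction and the long exact Hom sequence, $g^l$ annihilates every morphism from an iterated extension of $l$ induced objects to a shift of $Q$. Hence $g^{m+2}$ annihilates $\mathrm{id}_Q$, which proves (b). ∎

**Lemma 5.3.** *If $R$ is admissible and $f\in I$ is homogeneous, then $R/(f^n)$ is admissible for some $n\geq1$.*

*Proof.* Replace $Q$ by a semifree resolution over $kG\otimes R$. Then $Q$ is free as a graded $R$-module, and chain maps out of $Q$ that vanish in the derived category are null-homotopic. After replacing $f$ by a power, we may assume that
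$$\operatorname{Ann}_R(f)=\operatorname{Ann}_R(f^2),\qquad f=d\eta+\eta d\ \text{ on }Q,$$
where $\eta$ is a $kG\otimes R$-linear homotopy. We show that $R'=R/(f^3)$ is admissible.

Multiplication by $f$ is a bijection $fQ\to f^2Q$. So we can define a $kG\otimes R$-linear map of degree $-1$ by
$$s:f^2Q\to Q,\qquad s(fw)=\eta(w)\quad(w\in fQ).$$
It satisfies
$$ds+sd=\text{the inclusion }f^2Q\hookrightarrow Q,\qquad s(f^3Q)\subset f^2Q. \tag{7}$$

Put $\bar Q=Q/f^2Q$. By (7), $s$ induces a chain map $\bar s:(f^2Q/f^3Q)[1]\to\bar Q$. The exact sequence of dg $kG\otimes R'$-modules
$$0\to f^2Q/f^3Q\to Q/f^3Q\to\bar Q\to0$$
gives a morphism $\delta:\bar Q\to(f^2Q/f^3Q)[1]$ in $D(kG\otimes R')$. Choose its sign so that it acts on cohomology by $[y]\mapsto[dy]$. Put
$$\pi=1-\bar s\delta\in\operatorname{End}_{D(kG\otimes R')}(\bar Q).$$

By (7), the inclusion $f^2Q\to Q$ is null-homotopic. So $H^*(Q)\to H^*(\bar Q)$ is injective. A class in $H^*(\bar Q)$ is represented by some $y\in Q$ with $dy\in f^2Q$, and
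$$\pi[y]=[y-s(dy)].$$
By (7) again, $y-s(dy)$ is a cycle of $Q$. It equals $y$ if $y$ is already a cycle of $Q$. Hence $H^*(\pi)$ is a projection of $H^*(\bar Q)$ onto $H^*(Q)$.

Let $Q'$ be the homotopy colimit of $\bar Q\xrightarrow{\pi}\bar Q\xrightarrow{\pi}\cdots$ in $D(kG\otimes R')$. It is defined by a triangle
$$\bigoplus_{\mathbb N}\bar Q\to\bigoplus_{\mathbb N}\bar Q\to Q'\to\bigoplus_{\mathbb N}\bar Q[1]. \tag{8}$$
Its cohomology is the colimit of $H^*(\bar Q)$ along $H^*(\pi)$. So the composite $Q\to\bar Q\to Q'$ is an isomorphism in $D(kG\otimes R)$. This proves (a) for $Q'$.

For (b), let $g\in I$ be homogeneous. Some power $g^l$ is null-homotopic on $Q$. The homotopy is $R$-linear, so it descends to $\bar Q$. By (8), $g^{2l}$ then acts as zero on $Q'$ in $D(kG\otimes R')$. ∎

## 6. Proof of Theorem A

We use two results of Suslin, Friedlander and Bendel [SFB]; see also [FP, §§1 and 4]. Write $\theta_x^*$ for restriction along $k[t]/t^p\to kG$, $t\mapsto\theta_x$.

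* **(S1)** The map $x\mapsto\ker\big(\theta_x^*:H^{\rm ev}(G,k)\to H^{\rm ev}(k[t]/t^p,k)\big)$ is a bijection from the closed points of $X$ to those of $\operatorname{Proj}H^{\rm ev}(G,k)$.
* **(S2)** A finite-dimensional module $M$ is projective if $\theta_x^*M$ is free for every closed point $x$.

We identify the stable category $\operatorname{stmod}kG$ with $D^b(\operatorname{mod}kG)$ modulo perfect complexes [Ri]. Fix $R$ and $Q$ as in Proposition 5.1. Put $Z=\operatorname{Proj}R$, using the grading in which each $z_i$ has degree one.

### Step 1: cohomology classes give sections

For a module $M$, consider the complex
$$\cdots\to M\otimes L^{pn}\xrightarrow{\ \Theta\ }M\otimes L^{pn+1}\xrightarrow{\Theta^{p-1}}M\otimes L^{p(n+1)}\to\cdots,$$
with $M\otimes L^{pn}$ in degree $2n$. It is exact as a functor of $M$, and by Lemma 2.1 it is acyclic when $M$ is projective. Its cohomology in degree zero is $\mathcal H(M)$. So $\mathcal H$ is a functor on $\operatorname{stmod}kG$, and the connecting maps give natural isomorphisms
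$$\mathcal H(M[2n])\cong\mathcal H(M)\otimes L^{pn}.$$

Since $\mathcal H(k)=\mathcal O_X$, a stable morphism $\xi:k[-2n]\to M$ gives a section
$$\sigma(\xi)\in\Gamma(X,\mathcal H(M)\otimes L^{pn}).$$
By naturality, $\sigma(\xi\zeta)=\sigma(\xi)\sigma(\zeta)$ for $\zeta\in H^{\rm ev}(G,k)$.

The fibre of the complex at a closed point $x$ is the standard periodic complex computing the Tate cohomology $\hat H^*(k[t]/t^p,\theta_x^*M)$. After trivializing $L$ at $x$, the natural map
$$\mathcal H(M)\otimes k(x)\to\hat H^0(k[t]/t^p,\theta_x^*M) \tag{9}$$
therefore sends $\sigma(\xi)(x)$ to the class corresponding to $\theta_x^*\xi$ under periodicity. By Lemma 2.1, (9) is an isomorphism when $M$ has constant Jordan type.

By (S1), the sections $\sigma(\zeta_i)$ of $L^{pc}$ have no common zero. They define a morphism $X\to\mathbb P^m$, which by (S1) maps the closed points of $X$ bijectively onto those of $V(I)$. Since $X$ is reduced, we obtain a morphism
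$$\Psi:X\to Z,\qquad\Psi^*\mathcal O_Z(1)=L^{pc}.$$

This morphism is proper and bijective on $k$-points, so it is a finite universal homeomorphism. In characteristic $p$, a power of Frobenius factors through any finite universal homeomorphism of schemes of finite type [Ko, §6]. Thus there are an integer $e$ and a morphism of schemes $\Psi':Z\to X$ with
$$\Psi'\circ\Psi=F^e. \tag{10}$$
This is the integer $e$ of Theorem A.

### Step 2: an exact functor $\operatorname{Perf}(Z)\to\operatorname{stmod}kG$

Let $\mathcal K$ be the homotopy category of bounded complexes of finitely generated graded free $R$-modules. Totalize $C\in\mathcal K$ to a dg $R$-module by placing the degree $n$ part of $C^i$ in degree $i+2cn$. By (a), the complex $Q\otimes_R\operatorname{Tot}C$ has finite-dimensional total cohomology. This defines an exact functor
$$\Phi:\mathcal K\to\operatorname{stmod}kG,\qquad\Phi(C)=Q\otimes_R\operatorname{Tot}C.$$
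It sends $R(n)$ to $k[2cn]$, and multiplication by $z_i$ to $\zeta_i$.

The functor has the following property at every closed point $x\in X$.

> **(∗)** If the fibre at $\Psi(x)$ of the complex of vector bundles defined by $C$ is exact, then $\theta_x^*\Phi(C)$ is stably zero.

To see this, filter $C$ by its terms. This finite filtration gives a spectral sequence converging to $\hat H^*(k[t]/t^p,\theta_x^*\Phi(C))$. Its first page is the complex
$$C\otimes_R\hat H^*(k[t]/t^p,k),$$
where $z_i$ acts by $\theta_x^*\zeta_i$. Each $\theta_x^*\zeta_i$ is a scalar multiple of one invertible periodicity class, and these scalars are the homogeneous coordinates of $\Psi(x)$. So the first page is a direct sum of copies of the fibre of $C$ at $\Psi(x)$. If that fibre is exact, the Tate cohomology vanishes, and (∗) follows.

Let $\mathcal K_0\subset\mathcal K$ consist of the complexes whose sheafification is acyclic. By (∗) and (S2), $\Phi$ kills $\mathcal K_0$.

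By the Thomason–Neeman localization theorem, $\mathcal K/\mathcal K_0\to\operatorname{Perf}(Z)$ is fully faithful, and every perfect complex is a direct summand of an object in its image. Precisely, one applies [Ne, Theorem 2.1] to the localization $D(\operatorname{Gr}R)\to D(\operatorname{Qcoh}Z)$, whose kernel is generated by the twists of the Koszul complex on $z_0,\dots,z_m$.

So $\operatorname{Perf}(Z)$ is the idempotent completion of $\mathcal K/\mathcal K_0$. Idempotents split in $\operatorname{stmod}kG$. By [BS], $\Phi$ therefore extends to an exact functor
$$\Phi:\operatorname{Perf}(Z)\to\operatorname{stmod}kG.$$

Property (∗) holds for every perfect complex $C$. Indeed, choose $C'$ with $C\oplus C'$ in the image of $\mathcal K$. The cone of $0\oplus\mathrm{id}_{C'}$ is $C\oplus C[1]$. So $C\oplus C[1]$ is also in that image, and we may apply (∗) to it.

### Step 3: the image of a vector bundle

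Let $\mathcal G$ be a vector bundle of rank $s$ on $Z$, and put $M=\Phi(\mathcal G)$. We show that $M$ has stable constant type $[1]^s$ and that $\mathcal H(M)\cong\Psi^*\mathcal G$.

Fix a closed point $x\in X$. For large $n$ there are sections $u_1,\dots,u_s$ of $\mathcal G(n)$ that form a basis of its fibre at $\Psi(x)$. The cone of $u:\mathcal O_Z(-n)^s\to\mathcal G$ has exact fibre at $\Psi(x)$. By (∗), the map
$$\Phi(u):k[-2cn]^s\to M \tag{11}$$
becomes a stable isomorphism after applying $\theta_x^*$. Over $k[t]/t^p$, even shifts of $k$ are stably isomorphic to $k$. So $M$ has stable type $[1]^s$ at every $x$.

Next, $\Phi$ and $\sigma$ give a homomorphism of graded $R$-modules
$$\bigoplus_n\operatorname{Hom}(\mathcal O_Z(-n),\mathcal G)\to\bigoplus_n\underline{\operatorname{Hom}}(k[-2cn],M)\to\bigoplus_n\Gamma\big(X,\mathcal H(M)\otimes\Psi^*\mathcal O_Z(n)\big).$$
Sheafifying gives a map $\mathcal G\to\Psi_*\mathcal H(M)$. By adjunction we get
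$$\alpha:\Psi^*\mathcal G\to\mathcal H(M).$$

Under the isomorphism (9), the fibre of $\alpha$ at $x$ sends $u_i$ to the class of $\theta_x^*\Phi(u_i)$. These classes form a basis, because (11) restricts to a stable isomorphism. So $\alpha$ is a map of vector bundles that is bijective on every closed fibre. Hence it is an isomorphism.

### Step 4: conclusion

Given a vector bundle $\mathcal E$ of rank $s$ on $X$, put $M=\Phi(\Psi'^*\mathcal E)$. By Step 3 and (10), $M$ has stable constant Jordan type $[1]^s$, and
$$\mathcal F_1(M)=\mathcal H(M)\cong\Psi^*\Psi'^*\mathcal E=(F^e)^*\mathcal E.$$
The construction is functorial in $\mathcal E$. The functor $\Psi'^*$ preserves short exact sequences of vector bundles, and $\Phi$ takes these to triangles. This proves Theorem A. ∎

## References

* [Ba] P. Balmer, *Picard groups in triangular geometry and applications to modular representation theory*, Trans. Amer. Math. Soc. 362 (2010).
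* [BS] P. Balmer and M. Schlichting, *Idempotent completion of triangulated categories*, J. Algebra 236 (2001).
* [Be1] D. J. Benson, *Modules of constant Jordan type with one non-projective block*, Algebr. Represent. Theory 13 (2010).
* [Be2] D. J. Benson, *Modules of constant Jordan type and a conjecture of Rickard*, J. Algebra 398 (2014).
* [Be3] D. J. Benson, *Representations of Elementary Abelian p-Groups and Vector Bundles*, Cambridge Tracts in Mathematics 208, 2017.
* [BC] D. J. Benson and J. F. Carlson, *Complexity and multiple complexes*, Math. Z. 195 (1987).
* [BP] D. J. Benson and J. Pevtsova, *A realization theorem for modules of constant Jordan type and vector bundles*, Trans. Amer. Math. Soc. 364 (2012); arXiv:1007.3827.
* [CFP] J. F. Carlson, E. M. Friedlander and J. Pevtsova, *Modules of constant Jordan type*, J. Reine Angew. Math. 614 (2008); arXiv:0707.3845.
* [CFS] J. F. Carlson, E. M. Friedlander and A. Suslin, *Modules for $\mathbb Z/p\times\mathbb Z/p$*, Comment. Math. Helv. 86 (2011).
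* [FP] E. M. Friedlander and J. Pevtsova, *Constructions for infinitesimal group schemes*, Trans. Amer. Math. Soc. 363 (2011); arXiv:0802.2918.
* [FS] E. M. Friedlander and A. Suslin, *Cohomology of finite group schemes over a field*, Invent. Math. 127 (1997).
* [Ka] N. M. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).
* [Ko] J. Kollár, *Quotient spaces modulo algebraic groups*, Ann. of Math. 145 (1997).
* [Ne] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. École Norm. Sup. 25 (1992).
* [Ri] J. Rickard, *Derived categories and stable equivalence*, J. Pure Appl. Algebra 61 (1989).
* [St] J. Stark, *Detecting projectivity in sheaves associated to representations of infinitesimal groups*, arXiv:1309.1504.
* [SFB] A. Suslin, E. M. Friedlander and C. P. Bendel, *Support varieties for infinitesimal group schemes*, J. Amer. Math. Soc. 10 (1997).
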